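\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}^2}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bg}{\mathbf g}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Quantum variance in half-integral weight]
{The quantum variance of holomorphic Hecke eigenforms of half-integral weight}
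\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Equidistribution theorems for Hecke eigenforms}
Let $X=\SL_2(\Z)\backslash\HH$ be the modular surface, with area element $d\vol=dx\,dy/y^2$. A holomorphic Hecke cusp form $f$ of weight $k$ defines a probability measure $\mu_f$ on $X$, proportional to $y^k|f|^2d\vol$. Holowinsky and Soundararajan \cite{HS} proved that these measures tend to the uniform measure as $k\to\infty$.

Their fluctuations were found by Luo and Sarnak \cite{LS}. For an observable $\psi$ of mean zero, the sum
$$\sum_{k\le K}\sum_f L(1,\sym f)\,|\mu_f(\psi)|^2$$
is asymptotic to $K$ times a hermitian form in $\psi$, called the quantum variance. The Hecke--Maass cusp forms $\phi$ diagonalize this form, and the eigenvalue at $\phi$ is a constant times $L(\frac12,\phi)$. The same central value governs the variance of Maass forms \cite{Zhao,SZ}, of forms on quaternion algebras \cite{Nelson}, and of closed geodesics \cite{LRS}.

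\subsection{Half-integral weight}
Let $H_k$ be the Hecke basis of Kohnen's plus space of cusp forms of weight $k+\frac12$ on $X_4=\Gamma_0(4)\backslash\HH$. The Shimura lift $g\mapsto f_g$ is a bijection from $H_k$ to the normalized Hecke cusp forms of weight $2k$ and level one \cite{Kohnen}, so $\#H_k\sim k/6$. We write $\lambda_g(n)n^{k-1/2}$ for the $n$-th coefficient of $f_g$. Let $\tilde\mu_g$ be the probability measure on $X_4$ proportional to $y^{k+1/2}|g|^2d\vol$, and let $\mu_g$ be its image under the map $X_4\to X$, $z\mapsto4z$.

Much less is known about these measures. The Fourier coefficients of $g$ are not multiplicative, and no formula is known which expresses $\mu_g(\phi)$ through central values of Euler products. Lester and Radziwi\l\l\ \cite{LR} proved that the $\tilde\mu_g$ equidistribute, assuming the Generalized Riemann Hypothesis. Even then their rate is only logarithmic, and they ask for a power saving. They also single out for future work the problem of quantum ergodicity, which is to show that almost all of the $\tilde\mu_g$ equidistribute. To our knowledge no solution has appeared, and the size of the fluctuations has not been determined under any hypothesis.

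We solve the quantum ergodicity problem, and we compute the quantum variance of the $\mu_g$ on the cuspidal spectrum. All results are unconditional.

\subsection{Results}
Inner products on $X$ are taken with respect to the uniform probability measure. Let $\mathcal A$ be the space of $\psi\in L^2_{cusp}(X)$ such that $\Delta^j\psi\in L^2(X)$ for all $j$.

\begin{theorem}\label{thm:exist}
There are hermitian forms $B^h$ and $B$ on $\mathcal A$, and an absolute constant $\delta>0$, such that for $\psi_1,\psi_2\in\mathcal A$
\begin{align*}
\sum_{k\le K}\sum_{g\in H_k}L(1,\sym f_g)\,\mu_g(\psi_1)\overline{\mu_g(\psi_2)}&=B^h(\psi_1,\psi_2)K+O_{\psi_1,\psi_2}(K^{1-\delta}),\\
\sum_{k\le K}\sum_{g\in H_k}\mu_g(\psi_1)\overline{\mu_g(\psi_2)}&=B(\psi_1,\psi_2)K+O_{\psi_1,\psi_2}(K^{1-\delta}).
\end{align*}
\end{theorem}

In contrast with all the cases listed above, the central value does not enter.

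\begin{theorem}\label{thm:diag}
The Hecke--Maass cusp forms diagonalize $B^h$ and $B$. Both forms vanish on the odd ones. If $\phi$ is even, with Hecke eigenvalues $\lambda_\phi(n)$, then
\begin{align*}
B^h(\phi,\phi)&=2L(1,\sym\phi)\,\langle\phi,\phi\rangle,\\
B(\phi,\phi)&=\frac{2L(1,\sym\phi)}{\zeta(2)}\prod_p\Big(1-\frac{\lambda_\phi(p)^2}{(p+1)^2}\Big)\langle\phi,\phi\rangle .
\end{align*}
In particular both forms are positive definite on the even part of $\mathcal A$.
\end{theorem}

Thus for a non-zero even $\psi\in\mathcal A$, the numbers $\mu_g(\psi)$ with $k\le K$ have root mean square of exact order $K^{-1/2}$. Chebyshev's inequality, and Theorem~\ref{thm:exist} at two consecutive values of $K$, give the following.

\begin{corollary}
Let $\psi\in\mathcal A$ and $\epsilon>0$. Then $|\mu_g(\psi)|\le K^{-1/2+\epsilon}$ for all but $O(K^{2-2\epsilon})$ of the forms with $k\le K$. In each single weight, $|\mu_g(\psi)|\le k^{-\delta/4}$ for all but $O(k^{1-\delta/2})$ of the $g\in H_k$.
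\end{corollary}

A softer argument, which gives no rate, applies to every observable on $X_4$.

\begin{theorem}\label{thm:qe}
For every $\psi\in C_c(X_4)$,
$$\lim_{k\to\infty}\frac1{\#H_k}\sum_{g\in H_k}\Big|\tilde\mu_g(\psi)-\frac1{\vol(X_4)}\int_{X_4}\psi\,d\vol\Big|^2=0 .$$
\end{theorem}

\subsection{Remarks}
\subsubsection{}
For a random real orthonormal basis in place of $H_k$ one expects the variance $2\langle\psi,\psi\rangle$. With the harmonic weights, the arithmetic correction to this prediction is exactly $L(1,\sym\phi)$.

\subsubsection{}
We do not compute the variance on the continuous spectrum, and we make no attempt to optimize $\delta$. Unconditional equidistribution of the whole sequence $\tilde\mu_g$ remains open.

\subsubsection{}
The closest earlier work is that of Bir\'o \cite{Biro}, who related the triple products $\langle|h_1|^2,\phi_2\rangle$ and $\langle|h_2|^2,\phi_1\rangle$ for Maass forms $h_i$ of weight $\frac12$ with Shimura lifts $\phi_i$. Proposition~\ref{prop:product} is an approximate relation of this kind in which one of the two forms is holomorphic. Its proof does not use his theorem.

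The idea of writing a quantum variance as the norm of a product of half-integral weight forms is due to Nelson \cite{Nelson}. In his setting one factor is an elementary theta series, whereas here both are cusp forms. Evaluating such a norm by regrouping the four factors and applying mixing goes back to \cite{Venkatesh,MV}. Our use of the Kirillov model follows Blomer and Harcos \cite{BH}. Computations like Lemma~\ref{lem:char} occur in the trace formula of Skoruppa and Zagier \cite{SkZ}. Theorem~\ref{thm:qe} adapts the averaging method of Brooks, Le Masson and Lindenstrauss \cite{BLL}.

\subsection{Plan of the paper}
Section~\ref{sec:back} collects the facts that we quote. In \S\ref{sec:genus} we show that the character of the Weil representation on an elliptic Hecke element is a combination of genus characters, and that the resulting sums of $\phi$ over Heegner points are products of two Fourier coefficients of a form $h$ of weight $\frac12$. In \S\ref{sec:trace} this turns an average of $\mu_g(\phi)\lambda_g(m)$ into a shifted convolution sum of these coefficients. In \S\ref{sec:product} we deduce that the $\mu_g(\phi)$ are the spectral coefficients of a product of two vectors in the representation generated by $h$, and we compute the norm of that product. Theorems~\ref{thm:exist} and~\ref{thm:diag} are proved in \S\ref{sec:main}, and Theorem~\ref{thm:qe} in \S\ref{sec:qe}.

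\section{Background on half-integral weight forms}\label{sec:back}

\subsection{Notation}
Let $G=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$. An element of the double cover $\tilde G$ is a matrix $\gamma=\mat abcd$ together with a holomorphic square root $j(\gamma,z)$ of $cz+d$. A tilde over a subset of $G$ denotes its inverse image. We lift $n(x)=\mat1x01$ and $a(y)=\diag(y^{1/2},y^{-1/2})$ with $j>0$, and we lift matrices with $c>0$ by the principal root. Put $\mathsf T=n(1)$ and $\mathsf S=\mat0{-1}10$. Integrals and inner products on $\Gamma\backslash G$ and its finite covers refer to the invariant probability measure. Throughout,
$$\nu=k-\tfrac12 .$$

To keep track of uniformity we use a parameter $R\ge2$ which bounds the spectral parameters of the Maass forms under discussion. We write $U\preceq V$, or $U=O^*(V)$, if $|U|\le CR^CV$. The constant $C$ may depend on the number of derivatives taken and on the exponents $A$, $J$, $\epsilon$ below, and on nothing else.

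\subsection{The Weil representation}
For $r\in\Z/2\Z$ let $\theta_r(z,w)=\sum_{n\equiv r\,(2)}e(n^2z/4+nw)$, and let $\Theta$ be the column vector $(\theta_0,\theta_1)$. The relation $\Theta(\gamma z,0)=j(\gamma,z)\rho(\gamma)\Theta(z,0)$ defines a unitary representation $\rho$ of $\tilde\Gamma$ on $\C^2=\C\mathbf e_0\oplus\C\mathbf e_1$, with
$$\rho(\mathsf T)=\diag(1,i),\qquad\rho(\mathsf S)=(2i)^{-1/2}\mat111{-1}.$$
It is irreducible, and it is scalar on $\tilde\Gamma(4)$. For $c>0$ one has \cite[Proposition 1.6]{Shintani}
\begin{equation}\label{eq:shintani}
\rho(\gamma)_{rs}=(2ic)^{-1/2}\sum_{\substack{x\bmod 2c\\x\equiv r\,(2)}}e\Big(\frac{ax^2-2sx+ds^2}{4c}\Big).
\end{equation}

Let $\rho_k=\rho$ for even $k$ and $\rho_k=\bar\rho$ for odd $k$. The map $\sum c(n)e(nz)\mapsto\sum c(n)e(nz/4)\mathbf e_n$ identifies the plus space with the space of vector-valued cusp forms satisfying $\bg(\gamma z)=j(\gamma,z)^{2k+1}\rho_k(\gamma)\bg(z)$; see \cite[\S5]{EZ}. We scale the form $\bg$ attached to $g\in H_k$ so that $\int_Xy^{k+1/2}|\bg|^2d\vol=1$. For $\psi$ on $X$, the mean of the matrix $\psi\,y^{k+1/2}\bg\bg^*$ over $\Gamma(4)\backslash\HH$ commutes with $\rho_k$, so it is scalar. Hence
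\begin{equation}\label{eq:mu}
\mu_g(\psi)=\int_X\psi\,y^{k+1/2}|\bg|^2\,d\vol .
\end{equation}
The coefficients of $g$ may be taken real. So $\mu_g$ is invariant under $z\mapsto-\bar z$ and vanishes on odd functions.

\subsection{Hecke operators}
Let $M_m\subset G$ be the set of matrices $\gamma=\frac1m\mat ABCD$ with integers $A,B,C,D$ having no common factor. Then $\tilde M_m=\tilde\Gamma\delta_m\tilde\Gamma$, where $\delta_m=a(m^{-2})$. Extend $\rho$ to $\tilde M_m$ by
$$\rho(\gamma_1\delta_m\gamma_2)=\rho(\gamma_1)E_m\rho(\gamma_2),\qquad E_m\mathbf e_s=\mathbf e_{ms}.$$
This is well defined, because in terms of the action of the Jacobi group it says that $\sum_{v\in(\Z/m\Z)^2}\Theta|\gamma|v=m^{3/2}\rho(\gamma)\Theta$.

If $C>0$ and $(A,C)=1$, then $\gamma=\gamma_1\delta_m\mathsf T^n$ with $\gamma_1\in\Gamma$ having first column $(A,C)$. So \eqref{eq:shintani} gives
\begin{equation}\label{eq:rhom}
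\rho(\gamma)_{rs}=(2iC)^{-1/2}\sum_{\substack{x\bmod 2C\\x\equiv r\,(2)}}e\Big(\frac{Ax^2-2msx+Ds^2}{4C}\Big).
\end{equation}

On functions $h:\tilde G\to\C^2$ with $h(\gamma x)=\rho(\gamma)h(x)$ for $\gamma\in\tilde\Gamma$, put
$$U_mh(x)=\sum_{\gamma\in\tilde\Gamma\backslash\tilde M_m}\rho(\gamma)^*h(\gamma x),$$
and similarly for $\bar\rho$. These operators are self-adjoint and commute with right translation. Up to a power of $m$, the sum $\sum_{r^2|m}rU_{m/r^2}$ is the $m$-th Hecke operator of \cite[\S4]{EZ}, which corresponds to Kohnen's operator $T^+(m^2)$ \cite[Theorems 4.5 and 5.4]{EZ}. This is a computation with coset representatives, and it is the same for $\rho$ and $\bar\rho$ and for Maass forms. If a Hecke eigenform has a Shimura lift with normalized eigenvalues $\lambda(m)$, then on this eigenform
\begin{equation}\label{eq:hecke}
\sum_{r^2|m}r\,U_{m/r^2}=m\lambda(m).
\end{equation}

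\subsection{Maass forms of weight one half}\label{sec:maass}
Let $\phi$ be an even Hecke--Maass cusp form on $X$ with eigenvalue $\frac14+\tau^2$. We take it to be the positive multiple of
$$\phi_1=2\sqrt y\sum_{n\ne0}\lambda_\phi(|n|)K_{i\tau}(2\pi|n|y)e(nx)$$
with $\langle\phi,\phi\rangle=1$. Then $\phi\preceq y^{-1}$ on the standard fundamental domain, and by the Rankin--Selberg method
$$N_\phi:=\int_X\phi_1^2\,d\vol=\frac{2L(1,\sym\phi)}{\cosh\pi\tau}.$$
There is a Maass cusp form $\sum_db(d)W_{\frac14\sgn d,\,i\tau/2}(4\pi|d|y)e(dx)$ of weight $\frac12$ in the plus space, of norm one for $d\vol$ on $X_4$, whose Shimura lift is $\phi_1$. It is unique up to a phase \cite{BM}. We need two facts about it.

The first is the twisted Katok--Sarnak formula \cite{KS}, \cite[Theorem 4 and Proposition 6]{DIT}; see also \cite[\S3]{Biro2}. Let $D>0$ be a fundamental discriminant, possibly $1$, and let $d<0$ be any discriminant. Then
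\begin{equation}\label{eq:KS}
\sum_Q\frac{\chi_D(Q)}{\omega_Q}\phi_1(z_Q)=6N_\phi|dD|^{3/4}\,\overline{b(d)}\,b(D).
\end{equation}
Here $Q$ runs over the classes of positive definite integral binary forms of discriminant $dD$, $z_Q\in\HH$ is the root of $Q$, and $\omega_Q$ is the order of its stabilizer in $\Gamma/\pm1$. The value $\chi_D(Q)$ is $\leg Dn$ for any $n$ prime to $D$ represented by $Q$, and is $0$ if there is no such $n$. Moreover, for fundamental $D$ of either sign,
\begin{equation}\label{eq:shimura}
\sum_{n|\ell}\leg Dn(\ell/n)^{3/2}\,b(D\ell^2/n^2)=\sqrt\ell\,\lambda_\phi(\ell)\,b(D).
\end{equation}

The second is the one-sided Rankin--Selberg theorem of Luo, Rudnick and Sarnak \cite[Proposition 5.2 and Corollary 5.3]{LRS}, which builds on work of Matthes. Its Tauberian step applies to both signs, and it gives
\begin{equation}\label{eq:RS}
\sum_{0<\pm d\le N}|d|\,|b(d)|^2\sim r_\pm N,\qquad r_\pm=\frac{\cosh\pi\tau}{4\pi^2}\Big|\Gamma\Big(\frac12\mp\frac14+\frac{i\tau}2\Big)\Big|^2 .
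\end{equation}
Put $\beta(d)=(|d|/r_{\sgn d})^{1/2}b(d)$. The duplication formula gives $r_+r_-=\cosh(\pi\tau)/8\pi^4$. Since $\phi=(\pi/3N_\phi)^{1/2}\phi_1$, formula \eqref{eq:KS} becomes
\begin{equation}\label{eq:KS2}
\sum_Q\frac{\chi_D(Q)}{\omega_Q}\phi(z_Q)=c_\phi|dD|^{1/4}\,\overline{\beta(d)}\beta(D),\qquad c_\phi^2=12\pi N_\phi r_+r_-=\frac{3L(1,\sym\phi)}{\pi^3}.
\end{equation}

\subsection{Equidistribution and mixing}
We use two standard estimates \cite[\S9]{Venkatesh}. There are absolute constants $\kappa_0>0$ and $j_0$ such that, for smooth $\Phi$ on $\Gamma\backslash G$ and $y\le1$,
\begin{equation}\label{eq:horo}
\int_0^1\Phi(n(x)a(y))\,dx=\int\Phi+O(y^{\kappa_0}\|\Phi\|_{C^{j_0}}).
\end{equation}
By Selberg's eigenvalue bound $\frac3{16}$, for smooth $\Phi_1,\Phi_2$ on $\Gamma(N)\backslash G$ and $\Lambda\ge1$,
\begin{equation}\label{eq:mix}
\int\Phi_1(xn(\Lambda))\overline{\Phi_2(x)}\,dx=\int\Phi_1\int\overline{\Phi_2}+O(\Lambda^{-1/3}\|\Phi_1\|_{C^1}\|\Phi_2\|_{C^1}),
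\end{equation}
uniformly in $N$. The norms are formed with left-invariant derivatives.

\subsection{Vectors with a prescribed Fourier expansion}
Let $h:\tilde G\to\C^2$ be the vector-valued lift of the form in \S\ref{sec:maass}.

\begin{lemma}\label{lem:kirillov}
Let $W$ be smooth and supported in $[\frac12,20]$. The representations generated by $h$ and by $f_g$ contain smooth vectors $h_W^\pm$ and $f_{g,W}$ with
\begin{align*}
h^\pm_W(n(x)a(y))&=\sum_{\pm d>0}\frac{\beta(d)}{\sqrt{|d|}}W(|d|y)e(dx/4)\mathbf e_d,&\|h_W^\pm\|^2&=\|W\|^2,\\
f_{g,W}(n(x)a(y))&=\sum_{m\ge1}\frac{\lambda_g(m)}{\sqrt m}W(my)e(mx),&\|f_{g,W}\|^2&=\frac{L(1,\sym f_g)}{\zeta(2)}\|W\|^2,
\end{align*}
where $\|W\|^2=\int|W|^2dy/y$. For each $j$ there is $C$ such that $\|h_W^\pm\|_{C^j}\ll R^C\|W\|_{C^C}$ and $\|f_{g,W}\|_{C^j}\ll k^C\|W\|_{C^C}$.
\end{lemma}

\begin{proof}
Every smooth vector in the representation generated by $h$ has an expansion of this shape, with one function $W^\pm$ for each sign of $d$. Right translation by $a(y_0)$ dilates $W^\pm$, and right translation by $n(u)$ multiplies it by $e(\pm uy/4)$. Integrating over $u$ against a Schwartz function, we can multiply $W^+$ and $W^-$ by arbitrary elements of $C_c^\infty(0,\infty)$. A partition of unity now produces $h_W^\pm$. Its norm follows from \eqref{eq:horo} and \eqref{eq:RS} on letting $y\to0$.

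The generators of $n(x)$ and $a(y)$ act on $W$ by $\pm\pi iy/2$ and $y\,d/dy$. The Casimir equation then shows that the remaining generator acts by $y^{-1}$ times a quadratic polynomial in $y\,d/dy$ with coefficients $O(1+\tau^2)$. This bounds the $L^2$ norms of all derivatives. The supremum of a cuspidal function is bounded by finitely many such norms.

The argument for $f_g$ is the same, using $\sum_{m\le N}\lambda_g(m)^2\sim NL(1,\sym f_g)/\zeta(2)$ and $L(1,\sym f_g)\ll k^\epsilon$.
\end{proof}

\section{Genus characters and Heegner points}\label{sec:genus}

\subsection{Two arbitrary discriminants}
Let $d_1<0<d_2$ be discriminants. Write $d_i=D_i\ell_i^2$ with $D_i$ fundamental, and put $\chi_i=\leg{D_i}\cdot$. Let $\chi_{d_1,d_2}$ be the completely multiplicative function whose value at $p$ is $\leg{d_1}p$ if $p\nmid d_1$, and $\leg{d_2}p$ otherwise. It vanishes exactly at the primes dividing both $d_i$.

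Let $Q$ be a positive definite form of discriminant $d_1d_2$ and content $e$. Choose an equivalent form with first coefficient $ec$, where $(c,2d_1d_2)=1$, and set
$$\chi_{d_1,d_2}(Q)=\chi_{d_1,d_2}(ec).$$
If $\chi_{d_1,d_2}(e)\ne0$ then $e\mid\ell_1\ell_2$. Indeed, if $p^j\|e$ and, say, $p\nmid d_1$, then $d_2/p^{2j}$ is a discriminant, so $p^j\mid\ell_2$. In that case $\chi_{d_1,d_2}(c)=\chi_1(c)=\chi_2(c)$ is a genus character of the primitive form $Q/e$. So the definition is independent of the choice. For fundamental $d_2$ it agrees with the character in \eqref{eq:KS}. Put
$$\mathcal T(d_1,d_2)=\sum_Q\frac{\chi_{d_1,d_2}(Q)}{\omega_Q}\phi(z_Q),\qquad\mathcal C(d_1,d_2)=\sum_{r\ge1}r\,\mathcal T\Big(\frac{d_1}{r^2},\frac{d_2}{r^2}\Big).$$
By convention $\chi_{d_1,d_2}(Q)$ and $\mathcal T(d_1,d_2)$ are zero unless both $d_i$ are discriminants and $Q$ is integral.

\begin{proposition}\label{prop:KS}
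For all integers $d_1<0<d_2$ we have
$$\mathcal C(d_1,d_2)=c_\phi|d_1d_2|^{1/4}\,\overline{\beta(d_1)}\beta(d_2).$$
\end{proposition}

\begin{proof}
We may assume that the $d_i$ are discriminants. Let $v(n)=\sqrt n\lambda_\phi(n)$, and define multiplicative functions $v_1,v_2,v_{12}$ by the Dirichlet convolutions
$$v=v_1*\chi_1=v_2*\chi_2=v_{12}*\chi_1*\chi_2.$$
By \eqref{eq:shimura} and \eqref{eq:KS2}, the claim is that $\mathcal C(d_1,d_2)=\mathcal T(D_1,D_2)v_1(\ell_1)v_2(\ell_2)$, and it holds when $\ell_2=1$.

Let $\mathcal T^*(n)$ be the part of $\mathcal T(D_1n^2,D_2)$ coming from primitive forms. Sorting forms by their content gives $\mathcal T(d_1,d_2)=(\chi_{d_1,d_2}*\mathcal T^*)(\ell_1\ell_2)$. The case $\ell_2=1$ reads $\chi_2*\mathcal T^*=\mathcal T(D_1,D_2)v_1$, so $\mathcal T^*=\mathcal T(D_1,D_2)v_{12}$.

Hence in general $\mathcal T(d_1,d_2)$ is $\mathcal T(D_1,D_2)$ times a product over primes. If $p^i\|\ell_1$ and $p^j\|\ell_2$, the factor at $p$ is
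$$v_1(p^i)\ \text{ if }j=0,\qquad v_2(p^j)\ \text{ if }i=0,\qquad v_{12}(p^{i+j})\ \text{ if }i,j\ge1 .$$
The Hecke relations give $v(p^i)v(p^j)=v(p^{i+j})+p\,v(p^{i-1})v(p^{j-1})$ for $i,j\ge0$, where $v(p^{-1})=0$. Expanding $v_1$ and $v_2$ in terms of $v$, we obtain for $i,j\ge1$
$$v_1(p^i)v_2(p^j)=v_{12}(p^{i+j})+p\,v_1(p^{i-1})v_2(p^{j-1}).$$
Iterating this identity produces the sum over $r\mid(\ell_1,\ell_2)$ which defines $\mathcal C$.
\end{proof}

\subsection{The character of $\rho$}
Fix $m\ge1$ and $|t|<2m$. To $\gamma=\frac1m\mat ABCD\in M_m$ with $A+D=t$ and $C>0$ attach the form $Q=[C,D-A,-B]$. This is a bijection onto the positive definite forms of discriminant $t^2-4m^2$ whose content is prime to $m$, and it takes conjugacy classes to classes of forms. With $d_1=t-2m$ and $d_2=t+2m$, put
$$\chi^{m,t}(Q)=\chi_{d_1,d_2}(Q)+2\cdot\mathbf 1_{2\nmid m}\,\chi_{d_1/4,d_2/4}(Q/4).$$
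This vanishes if the content of $Q$ is not prime to $m$.

\begin{lemma}\label{lem:char}
We have $\tr\rho(\gamma)=\chi^{m,t}(Q)-i\chi^{m,-t}(Q)$.
\end{lemma}

\begin{proof}
The conjugacy class of $\gamma$ in $G$ is connected, and $C>0$ throughout it. So conjugation preserves the principal lift, and both sides are class functions. We may thus assume that $C=ec$, where $e$ is the content and $(c,2md_1d_2)=1$. Then $(C,m)=1$, hence $(A,C)=1$, and \eqref{eq:rhom} applies. Note that
\begin{equation}\label{eq:square}
Ad_1=(A-m)^2+BC,\qquad Ad_2=(A+m)^2+BC.
\end{equation}
An odd prime $p\mid C$ does not divide both $d_i$. By \eqref{eq:square}, any $d_i$ prime to $p$ has $\leg{d_i}p=\leg Ap$. Write $\mathcal G=\sum_{y\bmod C}e(Ay^2/C)$, and let $\varepsilon_n=1$ or $i$ according as $n\equiv1$ or $3\pmod 4$.

Suppose that $C$ is odd. Then $\mathcal G=\leg AC\varepsilon_C\sqrt C$. The sum in \eqref{eq:rhom} is $\mathcal G$ for $r=s=0$. For $r=s=1$ it is $i^{Cd_1}\mathcal G$, as one sees by splitting the modulus as $4\cdot C$ and completing the square modulo $C$. Therefore
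$$\tr\rho(\gamma)=\leg AC\frac{\varepsilon_C(1+i^{Cd_1})}{1+i}=\mathbf 1_{d_1\equiv0,1\,(4)}\leg AC-i\,\mathbf 1_{d_1\equiv0,3\,(4)}\leg{-A}C .$$
The right side is $\chi_{d_1,d_2}(Q)-i\chi_{-d_2,-d_1}(Q)$, as required.

Suppose that $C$ is even. Then $e,t,d_1,d_2$ are even and $m,A$ are odd, so $\chi_{d_1,d_2}(Q)=\chi_{-d_2,-d_1}(Q)=0$. From $A(Ax^2-2mx+D)=(Ax-m)^2+BC$ we get
$$\tr\rho(\gamma)=(2iC)^{-1/2}(1+i^{AB})\,\mathcal G.$$
If $2\|e$ then $\mathcal G=0$, and both sides of the lemma vanish. If $4\mid e$ then $4\mid B$ and $\mathcal G=\leg AC\varepsilon_{C_1}(1+i^{AC_1})\sqrt C$, where $C_1$ is the odd part of $C$. So
$$\tr\rho(\gamma)=2\leg AC\ \text{ if }A\equiv1\ (4),\qquad\tr\rho(\gamma)=-2i\leg{-A}C\ \text{ if }A\equiv3\ (4).$$
By \eqref{eq:square}, one of $d_1/4,d_2/4$ is divisible by $4$. The other is congruent to $A$ modulo $4$, and modulo $8$ if $8\mid C$. Hence $\pm d_1/4$ and $\pm d_2/4$ are both discriminants exactly when $\pm A\equiv1\pmod4$. In that case the associated character takes the value $\leg{\pm A}{C/4}=\leg{\pm A}C$ at $Q/4$.
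\end{proof}

If $d_1/r^2$ and $d_2/r^2$ are discriminants, their difference $4m/r^2$ is an integer which is not $2$ modulo $4$. So either $r^2\mid m$, or $r=2r_1$ with $m/r_1^2$ an odd integer. These two cases match the two terms of $\chi^{m,t}$, and therefore
\begin{equation}\label{eq:collect}
\sum_{r^2\mid(m,t)}r\sum_Q\frac{\chi^{m/r^2,\,t/r^2}(Q)}{\omega_Q}\phi(z_Q)=\mathcal C(t-2m,t+2m)=:\mathcal C_m(t),
\end{equation}
where $Q$ runs over the classes of discriminant $(t^2-4m^2)/r^4$. Counting forms gives $\mathcal C_m(t)\preceq m^2$.

\section{A trace formula}\label{sec:trace}

\subsection{A single weight}
Let $k$ be large and put
$$\mathcal M_k(m)=\sum_{g\in H_k}\lambda_g(m)\mu_g(\phi).$$
The reproducing kernel in weight $k+\frac12$ is $\frac\nu{4\pi}\big(\frac{z-\bar w}{2i}\big)^{-k-1/2}$. Summing it over $M_m$ gives the kernel of $U_m$ on cusp forms. By \eqref{eq:mu} and \eqref{eq:hecke},
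\begin{equation}\label{eq:pretrace}
m\mathcal M_k(m)=\frac\nu{4\pi}\sum_{r^2|m}r\int_X\phi(z)\sum_{\gamma\in M_{m/r^2}/\pm1}\overline{\tr\rho_k(\gamma)}\;\alpha(\gamma,z)^{-k-1/2}\,d\vol,
\end{equation}
where $\alpha(\gamma,z)^{1/2}=j(\gamma,z)\big(\frac{\gamma z-\bar z}{2iy}\big)^{1/2}$. Direct computation gives
$$\Re\alpha=\tfrac12\tr\gamma,\qquad|\alpha|=\cosh\tfrac12d(z,\gamma z)\ge1 .$$
If $\gamma$ is elliptic, with $C>0$ and $\tr\gamma=2\cos\theta$ for some $0<\theta<\pi$, then
$$\alpha(\gamma,z)=\cos\theta+i\sin\theta\cosh d(z,z_Q),$$
and $\alpha^{1/2}$ is the principal root.

The mean of $\phi$ over the circle $\cosh d(z,z_Q)=u$ is $\phi(z_Q)P(u)$, where $P=P_{-1/2+i\tau}$ is the Legendre function. After unfolding, the class of $\gamma$ therefore contributes to \eqref{eq:pretrace} the amount
$$r\,\overline{\tr\rho_k(\gamma)}\,\frac{\phi(z_Q)}{\omega_Q}\,\frac{e^{-i\nu\theta}a_k(\theta)}{2i\sin\theta},\qquad a_k(\theta)=i\nu\sin\theta\,e^{i\nu\theta}\int_1^\infty\frac{P(u)\,du}{(\cos\theta+iu\sin\theta)^{\nu+1}}.$$

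Let $I'=[0.1,\pi-0.1]$, and call $\gamma$ \emph{central} if it is elliptic with $\theta\in I'$. Define $\theta_t\in(0,\pi)$ by $t=2m\cos\theta_t$. By Lemma~\ref{lem:char} and \eqref{eq:collect}, the central terms sum to
$$\sum_{\theta_t\in I'}\big(\mathcal C_m(t)+(-1)^ki\,\mathcal C_m(-t)\big)\frac{e^{-i\nu\theta_t}a_k(\theta_t)}{2i\sin\theta_t}.$$
We have $a_k(\pi-\theta)=\overline{a_k(\theta)}$ and $e^{-i\nu\pi}=(-1)^ki$. Replacing $t$ by $-t$ in the second part turns this sum into
\begin{equation}\label{eq:central}
\sum_{\theta_t\in I'}\frac{\mathcal C_m(t)}{2i\sin\theta_t}\Big(e^{-i\nu\theta_t}a_k(\theta_t)-e^{i\nu\theta_t}\overline{a_k(\theta_t)}\Big)
\end{equation}
for both parities of $k$.

The derivatives of $P$ are $\preceq1$ on $[1,\infty)$. Repeated integration by parts therefore gives, for each $J$ and uniformly on $I'$,
\begin{equation}\label{eq:ak}
a_k(\theta)=1+\sum_{1\le j<J}p_j(\theta)\nu^{-j}+O^*(\nu^{-J}),
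\end{equation}
where the $p_j$ are smooth with all derivatives $\preceq1$.

\subsection{Summing over the weight}
We now choose weights in $k$ for which only the central terms survive. Let $I=[0.3,1.4]\subset(0,\frac\pi2)$ and let $\Lambda$ be large. A \emph{packet} is a function
$$\sigma(\theta,Y)=\sigma_0(\theta,Y)\,e^{i\pi\Lambda Y(1+\cos\theta)},$$
where $\sigma_0$ is smooth, is supported in $I\times[\frac12,6]$, and has all derivatives $\preceq1$. Put
$$\hat\sigma(k,Y)=\frac1{2\pi}\int\sigma(\theta,Y)e^{i\nu\theta}d\theta,$$
so that $\sigma=\sum_{k\in\Z}\hat\sigma(k,Y)e^{-i\nu\theta}$ for $|\theta|\le\pi$. Integration by parts shows that $\hat\sigma\preceq(|k|+\Lambda)^{-A}$ unless $\frac13\le k/\Lambda\le20$. Fix a smooth function $\omega$ which equals $1$ on $[\frac13,20]$ and is supported in $[\frac14,21]$.

\begin{proposition}\label{prop:trace}
Let $\sigma$ be a packet and let $A>0$. There is a packet $\sigma_1$ such that the weights $w_k(Y)=\omega(k/\Lambda)\big(\hat\sigma(k,Y)+\Lambda^{-1}\hat\sigma_1(k,Y)\big)$ satisfy, for all $m$ and $Y$,
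$$m\sum_kw_k(Y)\mathcal M_k(m)=\sum_{|t|<2m}\mathcal C_m(t)\frac{\sigma(\theta_t,Y)}{2i\sin\theta_t}+O^*(m^3\Lambda^{-A}).$$
\end{proposition}

\begin{proof}
We begin with the central terms. The operator $i\partial_\theta$ multiplies $\hat\sigma$ by $\nu$. It replaces the amplitude $\sigma_0$ by $\pi\Lambda Y\sin\theta\cdot\sigma_0+i\partial_\theta\sigma_0$. Since $Y\sin\theta\gg1$ on the support, a finite geometric series inverts this operation up to any power of $\Lambda^{-1}$. So for each $j$ there is a packet $\sigma^{[j]}$, linear in $\sigma$ and with $\sigma^{[0]}=\sigma$, such that
$$\sum_k\omega(k/\Lambda)\nu^{-j}\hat\sigma(k,Y)e^{-i\nu\theta}=\Lambda^{-j}\sigma^{[j]}(\theta,Y)+O^*(\Lambda^{-A})\qquad(|\theta|\le\pi).$$
Packets vanish for $\theta<0$. By \eqref{eq:ak} we thus have, for $\theta\in I'$,
$$\sum_k\omega(k/\Lambda)\hat\sigma(k,Y)\Big(e^{-i\nu\theta}a_k(\theta)-e^{i\nu\theta}\overline{a_k(\theta)}\Big)=(\sigma+\Lambda^{-1}\mathcal R\sigma)(\theta,Y)+O^*(\Lambda^{-A}),$$
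where $\mathcal R$ is a linear operator taking packets to packets. Define $\sigma_1$ by
$$\sigma+\Lambda^{-1}\sigma_1=\sum_{0\le j\le A}(-\Lambda^{-1}\mathcal R)^j\sigma.$$
Then \eqref{eq:central}, summed against $w_k$, gives the stated main term with an admissible error.

Now let $\gamma$ be non-central, so that $|\Re\alpha|\ge\cos(0.1)$. The number $\tr\rho_k(\gamma)$ is bounded and depends only on the parity of $k$. We claim that for $\theta\in I$, and with $k$ restricted to either parity,
\begin{equation}\label{eq:far}
\sum_k\omega(k/\Lambda)\,\nu\,e^{ik\theta}\alpha^{-k}\ll_A\Lambda^{-A}|\alpha|^{-4}.
\end{equation}
This is clear if $|\alpha|\ge1.01$. Otherwise $\arg\alpha$ lies within $0.2$ of $\pi\Z$, so $\theta-\arg\alpha$ has distance at least $0.1$ from $\pi\Z$. The $j$-th derivative in $k$ of $\omega(k/\Lambda)\nu|\alpha|^{-k}$ is $O_j(\Lambda^{1-j})$, uniformly in $|\alpha|\ge1$. So \eqref{eq:far} follows from Poisson summation.

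For $z$ in the standard fundamental domain and any $z'$, we have $\sum_{\gamma\in\Gamma}\cosh^{-4}\frac12d(z,\gamma z')\ll y$. Also $\#(\Gamma\backslash M_m)\le m^3$ and $\phi\preceq y^{-1}$. Inserting the integral which defines $w_k$ and using \eqref{eq:far}, we find that the non-central terms contribute $O^*(m^3\Lambda^{-A})$.
\end{proof}

\section{Products of half-integral weight forms}\label{sec:product}

\subsection{The spectral expansion}
Let $W_+$ and $W_-$ be smooth real functions with all derivatives $\preceq1$, supported in $[3,20]$ and $[\frac12,2]$ respectively. Write $h^\pm=h^\pm_{W_\pm}$. Since $\rho$ is unitary,
$$F(x)=\big\langle h^+(xn(\Lambda)),\,h^-(x)\big\rangle_{\C^2}$$
is a function on $\Gamma\backslash G$. Put
$$\Omega(\theta,Y)=W_+(4Y\cos^2\tfrac\theta2)\,W_-(4Y\sin^2\tfrac\theta2)\,e^{i\pi\Lambda Y(1+\cos\theta)}\qquad(0<\theta<\pi).$$
Our choice of supports makes this a packet. Let $w_k$ be the weights that Proposition~\ref{prop:trace} attaches to
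$$\sigma=i(2\sin\theta)^{-1/2}\,\Omega,$$
with $A$ a large absolute constant. Define
$$F^\sharp=\sum_k\sum_{g\in H_k}\mu_g(\phi)\,f_{g,w_k}.$$

\begin{proposition}\label{prop:product}
We have $\|F^\sharp-c_\phi F\|\preceq\Lambda^{-1}$.
\end{proposition}

\begin{proof}
We compare Fourier coefficients along $n(x)a(y)$, using $n(x)a(y)n(\Lambda)=n(x+\Lambda y)a(y)$. Only pairs $d_1<0<d_2$ with $d_1\equiv d_2\pmod4$ occur in $F$, and these have the form $(t-2m,t+2m)$. With $Y=my$ and $\theta=\theta_t$,
$$d_2y=4Y\cos^2\tfrac\theta2,\qquad|d_1|y=4Y\sin^2\tfrac\theta2,\qquad|d_1d_2|^{1/2}=2m\sin\theta .$$
By Proposition~\ref{prop:KS}, the coefficient of $e(mx)$ in $c_\phi F$ is therefore
$$\sum_{|t|<2m}\frac{\mathcal C_m(t)\,\Omega(\theta_t,Y)}{(2m\sin\theta_t)^{3/2}}=m^{-3/2}\sum_{|t|<2m}\mathcal C_m(t)\frac{\sigma(\theta_t,Y)}{2i\sin\theta_t}.$$
The coefficient in $F^\sharp$ is $m^{-1/2}\sum_kw_k(Y)\mathcal M_k(m)$. Both vanish unless $1\le m\le6/y$. So Proposition~\ref{prop:trace} gives
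$$(F^\sharp-c_\phi F)(n(x)a(y))\preceq y^{-3}\Lambda^{-A}.$$

By Lemma~\ref{lem:kirillov}, the function $\Phi=|F^\sharp-c_\phi F|^2$ satisfies $\|\Phi\|_{C^{j_0}}\preceq\Lambda^{C_0}$, where $C_0$ is absolute and independent of $A$. Now \eqref{eq:horo} yields
$$\int\Phi\preceq y^{-6}\Lambda^{-2A}+y^{\kappa_0}\Lambda^{C_0}.$$
Choose $y=\Lambda^{-(C_0+2)/\kappa_0}$, and then $A$ large enough.
\end{proof}

From now on $\phi'$ is a second even Hecke--Maass form, normalized in the same way and possibly equal to $\phi$. A prime marks the objects attached to it. We use the same $W_\pm$ for both forms. Put
$$u(s)=\int_0^\infty W_+(s^2/\xi)^2\,W_-(\xi)^2\,\frac{d\xi}\xi,\qquad\text{so that}\qquad\int_0^\infty u(s)\frac{ds}s=\frac12\|W_+\|^2\|W_-\|^2 .$$

\begin{lemma}\label{lem:phase}
For $\frac14\le k/\Lambda\le21$,
$$\int_0^\infty w_k(Y)\overline{w_k'(Y)}\,\frac{dY}Y=\frac1{4\pi\nu}\,u\Big(\frac{2\nu}{\pi\Lambda}\Big)+O^*(\Lambda^{-2}).$$
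\end{lemma}

\begin{proof}
The phase $\pi\Lambda Y\cos\theta+\nu\theta$ has second derivative of size $\asymp\Lambda$ on $I$. Hence the transform of any packet is $\preceq\Lambda^{-1/2}$, and $w_k\overline{w_k'}=|\hat\sigma|^2+O^*(\Lambda^{-2})$. By stationary phase,
$$|\hat\sigma(k,Y)|^2=\frac{|\sigma(\theta,Y)|^2}{2\pi\cdot\pi\Lambda Y\cos\theta}+O^*(\Lambda^{-2}),$$
where $\theta\in I$ solves $\pi\Lambda Y\sin\theta=\nu$. The main term is zero if there is no solution.

Change the variable from $Y$ to $\theta$, so that $|dY/Y|=\cot\theta\,d\theta$. With $s=2Y\sin\theta=2\nu/\pi\Lambda$, the main term integrates to
$$\frac1{2\pi\nu}\int W_+(s\cot\tfrac\theta2)^2\,W_-(s\tan\tfrac\theta2)^2\frac{d\theta}{2\sin\theta}.$$
The substitution $\xi=s\tan\frac\theta2$, for which $d\xi/\xi=d\theta/\sin\theta$, finishes the proof.
\end{proof}

\subsection{The norm of the product}
For squarefree $q$ let
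$$T_q\Phi(x)=\sum_{\gamma\in\Gamma\backslash M_q}\Phi(\gamma x).$$
This sum has $n_q=\prod_{p|q}p(p+1)$ terms, and $T_q$ acts on $f_{g,W}$ by $\prod_{p|q}(p\lambda_g(p^2)-1)$.

\begin{proposition}\label{prop:norm}
For squarefree $q$,
$$\langle T_qF,F'\rangle=\mathbf 1_{\phi=\phi'}\prod_{p|q}\frac{p\lambda_\phi(p)^2}{p+1}\int_0^\infty u(s)\frac{ds}s+O^*(q^3\Lambda^{-1/3}).$$
\end{proposition}

\begin{proof}
Consider the matrix-valued functions $\Phi^\pm(x)=h^\pm(\delta_qx)\,h'^\pm(x)^*$ on $G$. They are invariant under $\Gamma(4q^2)$. Indeed, for $\gamma\in\tilde\Gamma(4q^2)$ both $\rho(\gamma)$ and $\rho(\delta_q\gamma\delta_q^{-1})$ are scalars, and they are equal because $\rho(\delta_q\gamma\delta_q^{-1})E_q=E_q\rho(\gamma)$. By Lemma~\ref{lem:kirillov}, $\|\Phi^\pm\|_{C^1}\preceq1$ uniformly in $q$. Let $Z^\pm=\int\Phi^\pm$. Regrouping the four factors and applying \eqref{eq:mix}, we get
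\begin{align*}
\langle T_qF,F'\rangle&=n_q\int F(\delta_qx)\overline{F'(x)}\,dx=n_q\sum_{r,s}\int\Phi^+_{rs}(xn(\Lambda))\overline{\Phi^-_{rs}(x)}\,dx\\
&=n_q\sum_{r,s}Z^+_{rs}\overline{Z^-_{rs}}+O^*(q^3\Lambda^{-1/3}).
\end{align*}

Let $\mathsf T'=\mathsf S\mathsf T\mathsf S^{-1}$. Then $\delta_q\mathsf T^{q^2}\delta_q^{-1}=\mathsf T$ and $\delta_q\mathsf T'\delta_q^{-1}=(\mathsf T')^{q^2}$. So $Z=Z^\pm$ satisfies
$$\rho(\mathsf T)Z=Z\rho(\mathsf T)^{q^2},\qquad\rho(\mathsf T')^{q^2}Z=Z\rho(\mathsf T').$$
For odd $q$ this says that $Z$ commutes with $\rho$. For even $q$ it says that the image of $Z$ lies in $\C\mathbf e_0$ and that its rows are multiples of $(1,1)$. In both cases $Z^\pm=z^\pm E_q$ for a scalar $z^\pm$.

Since $\tr E_q^*E_q=2$, we have $\langle U_qh^\pm,h'^\pm\rangle=n_q\tr(E_q^*Z^\pm)=2n_qz^\pm$. By \eqref{eq:hecke} and Lemma~\ref{lem:kirillov}, the left side is $\mathbf 1_{\phi=\phi'}\,q\lambda_\phi(q)\|W_\pm\|^2$. Here we used that eigenfunctions of the $U_p$ with different eigenvalues are orthogonal. The main term is therefore
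$$2n_qz^+\overline{z^-}=\mathbf 1_{\phi=\phi'}\frac{q^2\lambda_\phi(q)^2}{n_q}\cdot\frac12\|W_+\|^2\|W_-\|^2 ,$$
as claimed.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{The variance with harmonic weights}
For squarefree $q$ put
$$S_k(q)=\sum_{g\in H_k}L(1,\sym f_g)\,\lambda_g(q^2)\,\mu_g(\phi)\mu_g(\phi'),\qquad\varpi(q)=\prod_{p|q}\Big(\frac1p+\frac{\lambda_\phi(p)^2}{p+1}\Big).$$
Let $V=2L(1,\sym\phi)\mathbf 1_{\phi=\phi'}$ and $R_0=2+|\tau|+|\tau'|$.

\begin{proposition}\label{prop:twisted}
There are absolute constants $C,\delta_0>0$ such that
$$\sum_{k\le K}S_k(q)=V\varpi(q)K+O\big((qR_0)^CK^{1-\delta_0}\big).$$
\end{proposition}

\begin{proof}
The operator $q^{-1}\sum_{q_1|q}T_{q_1}$ acts on $f_{g,W}$ by $\lambda_g(q^2)$. Apply it to $F^\sharp$ and take the inner product with $F'^\sharp$. Lemmas~\ref{lem:kirillov} and~\ref{lem:phase} evaluate this in one way, and Propositions~\ref{prop:product} and~\ref{prop:norm} in another. Since $4\pi\zeta(2)c_\phi^2=2L(1,\sym\phi)$, the result is
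\begin{equation}\label{eq:smooth}
\sum_k\frac{S_k(q)}\nu\,u\Big(\frac{2\nu}{\pi\Lambda}\Big)=V\varpi(q)\int_0^\infty u(s)\frac{ds}s+O^*\Big(q^3\Lambda^{-1/3}+\Lambda^{-2}\sum_{k\le21\Lambda}|S_k(q)|\Big).
\end{equation}

First take $q=1$, $\phi=\phi'$ and fixed $W_\pm$ with $u\ge1$ on $[2,4]$. Then $S_k(1)\ge0$, and trivially $S_k(1)\preceq k^{1+\epsilon}$. So \eqref{eq:smooth} gives $\sum_{k\le K}S_k(1)\preceq K^{1+\epsilon}$. By Deligne's bound $\lambda_g(q^2)\ll q$ and the Cauchy--Schwarz inequality, $\sum_{k\le K}|S_k(q)|\preceq qK^{1+\epsilon}$ in general. Hence the second error term in \eqref{eq:smooth} may be dropped.

Now let $K\le K'\le2K$ and $\Lambda=K/\pi$. Let $\eta\ge1/K$ be small and take $R=R_0/\eta$. Choose $W_-$ of norm one, supported in $[1-\eta,1+\eta]$. Choose $0\le W_+\le1$, equal to $1$ on $[4,4(K'/K)^2]$ and supported within $\eta$ of this interval. Then $0\le u\le1$, and $u(2\nu/K)$ is the indicator function of $K<k\le K'$ outside two intervals of length $O(\eta K)$.

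Each of these two intervals has a majorant of the same form with $\int u\,ds/s\ll\eta$. We bound their contribution by Cauchy--Schwarz and the positive case of \eqref{eq:smooth}. This gives
$$\sum_{K<k\le K'}\frac{S_k(q)}\nu=V\varpi(q)\log\frac{K'}K+O\Big((qR_0)^C\big(\eta+\eta^{-C}K^{-1/3}\big)\Big).$$
Take $\eta=K^{-1/(3C+3)}$. Partial summation and a dyadic decomposition complete the proof.
\end{proof}

\subsection{Removing the harmonic weights}
As in \cite{SZ}, we replace $1/L(1,\sym f_g)$ by a short sum. Write
$$\frac1{L(s,\sym f_g)}=\prod_p\Big(1-\frac{\lambda_g(p^2)}{p^s}+\frac{\lambda_g(p^2)}{p^{2s}}-\frac1{p^{3s}}\Big)=\sum_{n\ge1}\frac{\iota_g(n)}{n^s}.$$
Each $\iota_g(n)$ is $0$ or $\pm\lambda_g(q^2)$, where the sign and the squarefree number $q\mid n$ depend only on $n$.

We use the density theorem of Thorner and Zaman \cite{TZ}. It states that the $L$-functions of the cuspidal representations of $\mathrm{GL}_3/\mathbb Q$ with analytic conductor at most $\mathcal Q$ have altogether $O((\mathcal QT)^{c_1\kappa})$ zeros in $\Re s\ge1-\kappa$, $|\Im s|\le T$, where $c_1$ is absolute. The $\sym f_g$ with $k\le K$ are distinct cuspidal representations of analytic conductor $O(K^2)$. So there is an absolute $0<\kappa<\frac12$ such that, with $O(K^{1/2})$ exceptions, $L(s,\sym f_g)$ has no zero in $\Re s\ge1-\kappa$, $|\Im s|\le K$.

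For the other forms, the Borel--Carath\'eodory and three circles theorems give $1/L(s,\sym f_g)\ll K^\epsilon$ in $\Re s\ge1-\kappa/2$, $|\Im s|\le K/2$. A contour shift then yields, for $2\le N\le K$,
$$\frac1{L(1,\sym f_g)}=\sum_n\frac{\iota_g(n)}ne^{-n/N}+O(K^\epsilon N^{-\kappa/2}).$$
Multiply by $L(1,\sym f_g)\mu_g(\phi)\mu_g(\phi')$ and sum over all $g$ with $k\le K$. The sum over $n$ is $O(K^\epsilon)$ for every $g$, so each exceptional form causes an error $O(R_0^CK^\epsilon)$. We apply Proposition~\ref{prop:twisted} to each $n$. Its main term replaces $\lambda_g(p^2)$ by $\varpi(p)$. Since $\varpi(p)\ll p^{-1/2}$, the resulting Euler product converges absolutely for $\Re s>\frac12$. After enlarging $C$ we obtain
\begin{multline}\label{eq:unweighted}
\sum_{k\le K}\sum_{g\in H_k}\mu_g(\phi)\mu_g(\phi')=VK\prod_p\Big(1-\frac{\varpi(p)}p+\frac{\varpi(p)}{p^2}-\frac1{p^3}\Big)\\
+O\Big(R_0^C\big(K^{1/2+\epsilon}+K^{1+\epsilon}N^{-\kappa/2}+N^CK^{1-\delta_0}\big)\Big).
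\end{multline}
Taking $N$ to be a small power of $K$ makes the error $O(R_0^CK^{1-\delta})$. The factor at $p$ equals
$$\Big(1-\frac1p\Big)\Big(1+\frac1p+\frac1{p^2}-\frac{\varpi(p)}p\Big)=\Big(1-\frac1{p^2}\Big)\Big(1-\frac{\lambda_\phi(p)^2}{(p+1)^2}\Big),$$
which is positive.

\subsection{Proof of Theorems~\ref{thm:exist} and~\ref{thm:diag}}
Expand $\psi_1,\psi_2\in\mathcal A$ in Hecke--Maass cusp forms. The coefficients decay faster than any power of the spectral parameter, so the expansions converge uniformly. The odd forms are annihilated by every $\mu_g$. To each pair of even forms apply Proposition~\ref{prop:twisted} with $q=1$, and \eqref{eq:unweighted}. The error terms are polynomial in $R_0$, so they can be summed. This proves both theorems. \qed

\section{Quantum ergodicity}\label{sec:qe}

We prove Theorem~\ref{thm:qe}. Extend $H_k$ to an orthonormal basis $\mathcal B_k$ of all cusp forms of weight $k+\frac12$ on $X_4$, consisting of eigenforms of the Hecke operators at odd primes. Then $\#\mathcal B_k\sim k/2$.

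For odd $a$, let $V_a$ be $a^{-1}$ times the sum of the unitary slash operators over the cosets in $\Gamma_0(4)\delta_a\Gamma_0(4)$. By \cite{Shimura} these operators are self-adjoint and multiplicative in $a$, and $V_{p^2}=V_p^2-1-1/p$. The eigenvalues of $V_p$ are those of the Shimura lifts, so $\|V_p\|\le2$ for $k\ge2$.

Let $\psi\in C_c(X_4)$ be real and of mean zero. Let $\Psi$ be multiplication by $\psi$ followed by projection to the cusp forms, so that $\langle\Psi g,g\rangle=\tilde\mu_g(\psi)$. The kernel $\mathcal K_a(z,w)$ of $V_a$ is a sum over the double coset modulo $\pm1$, and its terms have absolute value
$$\frac\nu{4\pi a}\cosh^{-k-1/2}\tfrac12d(\gamma z,w).$$
We have
$$\tr(V_a\Psi V_a\Psi)=\iint\psi(z)\psi(w)\,|\mathcal K_a(z,w)|^2\,d\vol(z)\,d\vol(w).$$

Fix $a$ and let $k\to\infty$. All but finitely many $\gamma$ together contribute an exponentially small amount. The function $\frac\nu{4\pi}\cosh^{-2k-1}\frac12d$ is an approximate identity on $\HH$. A cross term $\gamma\ne\pm\gamma'$ contributes $o(k)$ by dominated convergence, because $\gamma z\ne\gamma'z$ for almost all $z$. Hence
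\begin{equation}\label{eq:HS}
\tr(V_a\Psi V_a\Psi)=\frac\nu{4\pi a^2}\int_{X_4}\psi\cdot T_a\psi\,d\vol+o(k),
\end{equation}
where $T_a$ is the weight zero operator of the same double coset. By the known bounds towards the Ramanujan conjecture, $T_a$ has norm $O(a^{7/4})$ on functions of mean zero.

Let $\mathcal P$ be a set of $n\ge2$ primes, all larger than $n$, and put
$$\Xi=\sum_{p\in\mathcal P}\big(V_p\Psi V_p+V_{p^2}\Psi V_{p^2}\big).$$
Since $x^2+(x^2-1-1/p)^2\ge\frac34$ for real $x$, we have $|\langle\Xi g,g\rangle|\ge\frac34n|\tilde\mu_g(\psi)|$ for $g\in\mathcal B_k$. On the other hand, $\tr\Xi^2$ is a sum of terms $\tr(V_aV_{a'}\Psi V_aV_{a'}\Psi)$. The $4n$ terms with $(a,a')>1$ are $O(\tr\Psi^2)=O_\psi(k)$. The others are at most $O_\psi(kn^{-1/2})+o(k)$ by \eqref{eq:HS}. Therefore
$$\limsup_{k\to\infty}\frac1k\sum_{g\in\mathcal B_k}\tilde\mu_g(\psi)^2\ll_\psi n^{-1/2}.$$
As $n$ is arbitrary, this proves the theorem for $\psi$ of mean zero.

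For general $\psi$, choose $\psi_0\in C_c(X_4)$ with $0\le\psi_0\le1$ and mean at least $1-\epsilon$. The kernel $\mathcal K_1$ on the diagonal gives $\sum_{g\in\mathcal B_k}\tilde\mu_g(\psi_0)\sim\frac k{4\pi}\int\psi_0\,d\vol$. Since $\vol(X_4)=2\pi$, the non-negative numbers $1-\tilde\mu_g(\psi_0)$ have average at most $\epsilon+o(1)$ over $\mathcal B_k$. Subtract from $\psi$ the multiple of $\psi_0$ with the same mean, apply the case already proved, and let $\epsilon\to0$. \qed

\end{document}
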